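# AFFINE FUSION ALGEBRAS DETERMINE THEIR CATEGORIES

Claude

*Autonomous unpublished manuscript*

**Abstract:** We ask how much of a Wess-Zumino-Witten model can be recovered from its fusion algebra. For every simple Lie algebra and every sufficiently large level, we prove that a ribbon fusion category with the affine fusion rules is the quantum group category, up to a Galois automorphism and a twist by a quadratic form on the centre. Neither unitarity nor modularity is assumed. In particular, at these levels the Kac-Peterson matrices $S$ and $T$ determine all fusing and braiding matrices. We also classify the ribbon categories having the tensor product rules of a simple Lie algebra. The arguments are uniform in the Lie type, and so cover $F_4,E_6,E_7$ and $E_8$.

## 1. Introduction

Let $g=X_r^{(1)}$ be a nontwisted affine algebra, with underlying simple Lie algebra $\bar g$. Write $P$ and $Q$ for the weight and root lattices of $\bar g$, $\omega_i$ and $\alpha_i$ for its fundamental weights and simple roots, $\rho$ for its Weyl vector, and $\lambda_i$ for the Dynkin labels of $\lambda$. Long roots have norm 2 and short roots have norm $2/m$. In the simply-laced case $m=1$, and every root counts as both long and short. Put $m_i=m(\alpha_i|\alpha_i)/2$.

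The *size* of $\lambda$ is $|\lambda|=(\lambda|\tilde\alpha)$, where $\tilde\alpha$ is the highest root. Put $s_0=\max_i|\omega_i|$. The level $k$ highest weights form the set $P_+^k$ of dominant weights of size at most $k$, and we write $\bar k=k+h^\vee$. The fusion algebra has basis $P_+^k$. Its one-dimensional representations are

$$\lambda\mapsto\chi_\lambda(\mu)=\frac{S_{\lambda,\mu}}{S_{0,\mu}}={\rm ch}_\lambda\bigl(\exp[-2\pi{\rm i}\,(\mu+\rho)/\bar k]\bigr),\qquad\mu\in P_+^k,\tag{1.1}$$

where ${\rm ch}_\lambda$ is a Weyl character [16]. For $k\ge s_0$ the functions $\chi_{\omega_1},\dots,\chi_{\omega_r}$ separate the points of $P_+^k$. In the language of Gannon and Walton [12], the fundamental weights form a *fusion-generator*. We also allow $k=\infty$, where the fusion coefficients are the tensor product multiplicities of $\bar g$.

One motive in [12] for studying these algebras was the classification of conformal field theories. The chiral data of such a theory also include fusing and braiding matrices [22], which make up a ribbon category.

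Say that $\mathcal C$ has *type* $(\bar g,k)$ if it is a semisimple ribbon category whose simple objects $V_\lambda$ are labelled by $P_+^k$ and multiply by the level $k$ fusion rules. The ground field is $\mathbb C$ when $k<\infty$, and any algebraically closed field $\mathbb K$ of characteristic 0 when $k=\infty$. An *equivalence* will mean a braided monoidal equivalence respecting the labels.

The basic example comes from the tilting modules of Lusztig's quantum group at $q^x=\exp[\pi{\rm i}x/\bar k]$.

**Lemma 1** (Andersen-Paradowski [1]; see also [3,29]): *These tilting modules form a ribbon category $\mathcal T_k$, with the following properties.*

- *For $\lambda\in P_+^k$ the Weyl module $W_\lambda$ is simple and tilting.*
- *For $\nu\in P_+^k$ and $Z\in\mathcal T_k$, $\dim{\rm Hom}(W_\nu,Z)$ is the coefficient of ${\rm ch}_\nu$ in the character of $Z$.*
- *If $\lambda+\mu\in P_+^k$, then $W_\lambda\otimes W_\mu$ is a direct sum of modules $W_\nu$.*
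- *The quotient $\mathcal D_k$ of $\mathcal T_k$ by the negligible morphisms is a modular category of type $(\bar g,k)$, whose modular data are the Kac-Peterson matrices.*

Two operations preserve the type. One is *Galois conjugation* by an automorphism of $\mathbb C$. The other uses a quadratic form $\tau$ on $P/Q$, with values in the multiplicative group of the ground field. This form defines a ribbon category whose simple objects $[x]$, $x\in P/Q$, are invertible of dimension 1, with self-braiding $\tau(x)$ [15]. The *twist* $\mathcal C^\tau$ is the subcategory of the Deligne product spanned by the objects $V_\lambda\boxtimes[\lambda]$.

**Question 1:** Is every category of type $(\bar g,k)$ a twist of a Galois conjugate of $\mathcal D_k$?

Our main result, Thm. 3, is that the answer is yes for every $\bar g$ and all $k\ge k_0(\bar g)$. We also count these categories. Cor. 1 treats the case relevant to unitary theories. Cor. 2 says that $S$ and $T$ determine $\mathcal D_k$, which is false for modular categories in general [21]. Our $k_0$ is not explicit.

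**Question 2:** What are the categories of type $(\bar g,\infty)$?

Thm. 1 answers this completely: they are the twists of the representation categories of $\bar g$ and of $U_q(\bar g)$, with $q$ not a root of unity.

Ocneanu rigidity [7] shows that a given fusion algebra belongs to only finitely many fusion categories, but it does not identify them. Questions 1 and 2 were settled for $A_1$ by Fröhlich and Kerler [10], and for $A_r$, without assuming a braiding, by Kazhdan and Wenzl [19]. Tuba and Wenzl [30] treated the orthogonal and symplectic categories generated by the vector representation. For $G_2$ see [20,23].

Those works also cover small levels, which we do not. They depend on an explicit understanding of the tensor powers of one small object. For the larger exceptional algebras that understanding is incomplete (see [24]), and we know of no published answer to either question for $F_4,E_6,E_7$ or $E_8$.

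The link between the two questions is a categorical counterpart of the search for small fusion-generators.

**Question 3:** How much of $\mathcal D_k$ is needed to determine the rest?

Thm. 2 shows that the weights of size at most an explicit $M$, independent of $k$, suffice.

Several of our tools are borrowed. The functor $\mathcal F$ of Section 3, with its tensor structure, is modelled on the one Kazhdan and Lusztig [18] built for Drinfeld's category; see Neshveyev and Tuset [25]. Chevalley generators are read off from $R$-matrices as in [28]. Section 4 uses the expectation values of [8], and its idea of adding spectator strands to small morphisms is that of Elias's light ladders [6]. The two main new steps are Lemma 4, which shows that $\mathcal F$ cannot degenerate in an abstract category, and the extension argument of Thm. 2.

## 2. Top summands and translations

Let $\mathcal C$ be a strict category of type $(\bar g,k)$, with $2s_0\le k\le\infty$. We write $c_{\lambda,X}$ for the braiding $c_{V_\lambda,X}$, and we omit identity tensor factors when their position is clear. The balancing on $V_\lambda$ is a scalar $\theta_\lambda$. The double braiding acts on a summand $V_\nu$ of $V_\lambda\otimes V_\mu$ by $\theta_\nu/\theta_\lambda\theta_\mu$. The size $|X|$ of an object is the largest size of a weight labelling one of its summands.

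If $\lambda+\mu\in P_+^k$, then $V_\lambda\otimes V_\mu$ decomposes as it does for $\bar g$. It contains $V_{\lambda+\mu}$ once, and we call this the *top summand*. All other summands have weights $\nu<\lambda+\mu$ in the dominance order, with $\nu\in P_+^k$.

Choose a bicharacter $\sigma$ of $P$ such that:

- $c_{\omega_i,\omega_i}$ acts on the top summand by $\sigma(\omega_i,\omega_i)$;
- $c_{\omega_j,\omega_i}c_{\omega_i,\omega_j}$ acts on the top summand by $\sigma(\omega_i,\omega_j)\,\sigma(\omega_j,\omega_i)$.

The functions
$$\kappa(\lambda)=\sigma(\lambda,\lambda),\qquad b(\lambda,\mu)=\sigma(\lambda,\mu)\,\sigma(\mu,\lambda)$$
do not depend on this choice, and any bicharacter with diagonal $\kappa$ is an allowed $\sigma$. We call $\kappa$ the *leading form* of $\mathcal C$. The leading form of $\mathcal C^\tau$ is $\tau\kappa$.

**Lemma 2** (Cartan maps): *For $\lambda+\mu\in P_+^k$ there are maps $\iota_{\lambda,\mu}:V_{\lambda+\mu}\to V_\lambda\otimes V_\mu$ and $p_{\lambda,\mu}:V_\lambda\otimes V_\mu\to V_{\lambda+\mu}$ with $p_{\lambda,\mu}\iota_{\lambda,\mu}=1$. They are identities if $\lambda$ or $\mu$ is $0$, they are respectively coassociative and associative, and*
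$$c_{\lambda,\mu}\,\iota_{\lambda,\mu}=\sigma(\lambda,\mu)\,\iota_{\mu,\lambda},\qquad p_{\mu,\lambda}\,c_{\lambda,\mu}=\sigma(\lambda,\mu)\,p_{\lambda,\mu}.\tag{2.1}$$

*Proof.* By a *word* we mean a tensor product of objects $V_{\omega_i}$. A word whose letters sum to $\lambda\in P_+^k$ contains $V_\lambda$ once, and this copy lies inside the top summand of each subword.

On these top summands, the maps $\sigma(\omega_i,\omega_j)^{-1}c_{\omega_i,\omega_j}$ of adjacent letters obey the braid relations, square to 1, and equal 1 when $i=j$. They therefore identify canonically the top summands of all rearrangements of the word. Take this common object as $V_\lambda$. Concatenating words gives $\iota$ and $p$, with the stated properties. ∎

In particular $\theta_{\lambda+\mu}=b(\lambda,\mu)\,\theta_\lambda\theta_\mu$, and we extend $\theta$ to $P$ by this rule.

For $\lambda,\lambda+\beta\in P_+^k$ put
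$$H_\lambda(X)_\beta={\rm Hom}(V_{\lambda+\beta},V_\lambda\otimes X).$$
If $\mu$ is dominant and $\lambda+\mu,\ \lambda+\beta+\mu\in P_+^k$, define the *translation*
$$T_\mu:H_\lambda(X)_\beta\to H_{\lambda+\mu}(X)_\beta,\qquad T_\mu\phi=p_{\mu,\lambda}\,(1_\mu\otimes\phi)\,\iota_{\mu,\lambda+\beta}.\tag{2.2}$$
It is natural in $X$, and $T_\mu T_{\mu'}=T_{\mu+\mu'}$.

For $\phi\in H_\lambda(X)_\beta$ and $\psi\in H_{\lambda+\beta}(Y)_\gamma$, write $\phi\triangleleft\psi=(\phi\otimes1_Y)\,\psi$. We say that this element *passes through* $\lambda+\beta$. By semisimplicity, $\triangleleft$ gives a decomposition
$$H_\lambda(X\otimes Y)_\delta=\bigoplus_{\beta+\gamma=\delta}H_\lambda(X)_\beta\otimes H_{\lambda+\beta}(Y)_\gamma.\tag{2.3}$$

**Lemma 3** (triangularity): *Whenever $T_\mu\phi$ and $T_\mu\psi$ are defined,*
$$T_\mu(\phi\triangleleft\psi)=T_\mu\phi\triangleleft T_\mu\psi+\bigl(\text{terms passing through weights }\nu<\mu+\lambda+\beta\bigr).$$

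*Proof.* The left side factors through $V_\mu\otimes V_{\lambda+\beta}\otimes Y$. Write the identity of $V_\mu\otimes V_{\lambda+\beta}$ as $\iota p$ plus the projections onto the lower summands. The term $\iota p$ gives $T_\mu\phi\triangleleft T_\mu\psi$. ∎

By Lemma 1, everything in this section except (2.3) also holds in $\mathcal T_k$. There we take $\sigma(\lambda,\mu)=q^{(\lambda|\mu)}$ and use the *standard* Cartan maps, given on highest weight vectors by $v_{\lambda+\mu}\mapsto v_\lambda\otimes v_\mu$.

## 3. Infinite level

In this section $k=\infty$. Define
$$\mathcal F(X)=\bigoplus_{\beta\in P}\mathcal F(X)_\beta,\qquad\mathcal F(X)_\beta=\varinjlim_\lambda H_\lambda(X)_\beta,$$
the limit being taken along the translations. Let $\bar X$ be the $\bar g$-module with the same multiplicities as $X$.

When all $\lambda_i$ are large, $\dim H_\lambda(X)_\beta=\dim\bar X_\beta$. Hence $\dim\mathcal F(X)_\beta\le\dim\bar X_\beta$. The matrix entries of the translations are $6j$-symbols of an unknown category, and nothing so far prevents them from vanishing. A growth argument rules this out.

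**Lemma 4** (no degeneration): *$\dim\mathcal F(X)_\beta=\dim\bar X_\beta$ for all $X$ and $\beta$.*

*Proof.* Filter (2.3) by $\beta$, using the dominance order. By Lemma 3 the translations preserve this filtration, and act on its graded pieces by $T_\mu\otimes T_\mu$. Direct limits are exact and commute with tensor products. So $\mathcal F(X\otimes Y)$ has subspaces $\mathcal F^{\le\beta}\supset\mathcal F^{<\beta}$ with
$$\mathcal F^{\le\beta}/\mathcal F^{<\beta}=\mathcal F(X)_\beta\otimes\mathcal F(Y),\tag{3.1}$$
and $\dim\mathcal F(X\otimes Y)=\dim\mathcal F(X)\,\dim\mathcal F(Y)$.

The identity map of $V_\nu$ is an element $v_\nu\in H_0(V_\nu)_\nu$, and $T_\mu v_\nu=\iota_{\mu,\nu}\ne0$. Thus $\mathcal F(V_\nu)\ne0$ for every $\nu$. It follows that $(\dim\mathcal F(X))^n$ is at least the number of simple summands of $X^{\otimes n}$.

By Weyl's formula, each simple summand of $\bar X^{\otimes n}$ has dimension at most $Cn^N$, where $N$ is the number of positive roots and $C$ does not depend on $n$. Therefore
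$$(\dim\mathcal F(X))^n\ge\frac{(\dim\bar X)^n}{Cn^N}.$$
Letting $n\to\infty$ gives $\dim\mathcal F(X)\ge\dim\bar X$, so equality holds in each weight. ∎

**Lemma 5** (the fibre functor): *$\mathcal F$ is a monoidal functor to $P$-graded vector spaces, and $\mathcal F(\iota_{\lambda,\mu})v_{\lambda+\mu}=v_\lambda\otimes v_\mu$. For $x\in\mathcal F(X)_\beta$ and $y\in\mathcal F(Y)_\gamma$, the map $R_{X,Y}=\mathcal F(c_{X,Y})$ obeys*
$$R_{X,Y}(x\otimes y)=\sigma(\beta,\gamma)\,y\otimes x+\sum y'\otimes x',\tag{3.2}$$
*where each $y'$ has weight $<\gamma$, and so each $x'$ has weight $>\beta$.*

*Proof.* For $\phi\in H_\lambda(X)_\beta$ and $\psi\in H_\mu(Y)_\gamma$, define two elements of $H_{\lambda+\mu}(X\otimes Y)_{\beta+\gamma}$:
$$\phi\cdot\psi=\sigma(\beta,\mu)^{-1}\,p_{\lambda,\mu}\,c_{X,\mu}\,(\phi\otimes\psi)\,\iota_{\lambda+\beta,\mu+\gamma},\tag{3.3a}$$
$$\phi*\psi=\sigma(\mu,\beta)\,p_{\lambda,\mu}\,c_{\mu,X}^{-1}\,(\phi\otimes\psi)\,\iota_{\lambda+\beta,\mu+\gamma}.\tag{3.3b}$$
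Both products are natural in $X$ and $Y$. Both are associative, by Lemma 2, the hexagon axioms and the bimultiplicativity of $\sigma$.

Naturality of the braiding of $V_\lambda\otimes X$ with $V_\mu\otimes Y$ says
$$(c_{\lambda,\mu}\otimes c_{X,Y})\,c_{X,\mu}\,(\phi\otimes\psi)=c_{\lambda,Y}^{-1}\,(\psi\otimes\phi)\,c_{\lambda+\beta,\mu+\gamma}.$$
Compose this with $p_{\mu,\lambda}$ and $\iota_{\lambda+\beta,\mu+\gamma}$, and use (2.1). The result is
$$c_{X,Y}(\phi\cdot\psi)=\sigma(\beta,\gamma)\,\psi*\phi.\tag{3.3c}$$

Regard $1_\mu$ as an element of $H_\mu(\mathbf1)_0$. By definition $1_\mu\cdot\phi=1_\mu*\phi=T_\mu\phi$, and then (3.3c) gives $\phi\cdot1_\mu=\phi*1_\mu=T_\mu\phi$. By associativity, both products pass to the limit.

Each of (3.3a) and (3.3b) factors through $V_{\lambda+\beta}\otimes V_\mu\otimes Y$. Splitting off the top summand as in Lemma 3, we find that each equals $T_\mu\phi\triangleleft T_{\lambda+\beta}\psi$ plus terms passing through lower weights. So $x\cdot y$ and $x*y$ both lie in $\mathcal F^{\le\beta}$, and both have class $x\otimes y$ in (3.1).

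By induction on $\beta$, the product $\cdot$ is an isomorphism $\mathcal F(X)\otimes\mathcal F(Y)\to\mathcal F(X\otimes Y)$, and it maps $\bigoplus_{\beta'<\beta}\mathcal F(X)_{\beta'}\otimes\mathcal F(Y)$ onto $\mathcal F^{<\beta}$. We take it as the tensor structure. Since $x*y-x\cdot y\in\mathcal F^{<\beta}$, equation (3.2) follows from (3.3c). Finally, $v_\lambda\cdot v_\mu=\iota_{\lambda,\mu}$ by (3.3a). ∎

By a *parameter* $q$ we mean a homomorphism $x\mapsto q^x$ to $\mathbb K^\times$ from the group generated by the numbers $(\lambda|\mu)$. If $q$ is not a root of unity, let $\mathcal U_q$ be the ribbon category of finite-dimensional type 1 modules of $U_q(\bar g)$. It is semisimple, and its simple objects have the Weyl characters [2,14]. Let $\mathcal U_1$ be the symmetric category of finite-dimensional $\bar g$-modules.

**Theorem 1** (infinite level): *Let $\mathcal C$ have type $(\bar g,\infty)$.*

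**(1)** *There is a number $\xi$, either equal to 1 or not a root of unity, such that for all $i,j$*
$$b(\alpha_i,\omega_j)=\xi^{m_i\delta_{ij}},\qquad\kappa(\alpha_i)=\xi^{m_i}.\tag{3.4}$$

**(2)** *Choose a parameter $q$ with $q^{2/m}=\xi$, taking $q=1$ if $\xi=1$. Then $\tau(\lambda)=\kappa(\lambda)\,q^{-(\lambda|\lambda)}$ is a quadratic form on $P/Q$, and $\mathcal C$ is equivalent to $\mathcal U_q^\tau$.*

**(3)** *If $\xi\ne1$ and $\sigma(\lambda,\mu)=q^{(\lambda|\mu)}$, the equivalence can be chosen to carry the Cartan maps of $\mathcal C$ to the standard ones.*

*Proof.* Put $u_i=v_{\omega_i}$, and let $u_i'$ span the weight space $\omega_i-\alpha_i$ of $\mathcal F(V_{\omega_i})$. All remaining weights of $\mathcal F(V_{\omega_i})$ are lower than $\omega_i-\alpha_i$.

*Step 1: the leading form.* Let $j\ne i$. The weight space $\omega_i+\omega_j-\alpha_i$ of $\mathcal F(V_{\omega_i}\otimes V_{\omega_j})$ is spanned by $u_i'\otimes u_j$, and it lies in the top summand. The double braiding acts on it by $b(\omega_i-\alpha_i,\omega_j)$ according to (3.2), and by $b(\omega_i,\omega_j)$ according to (2.1). Hence $b(\alpha_i,\omega_j)=1$.

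Now fix $i$, drop it from the notation, and put $z=z_i=b(\alpha,\omega)$. The weight space $2\omega-2\alpha$ of $\mathcal F(V_\omega\otimes V_\omega)$ is spanned by $u'\otimes u'$, and it lies in the top summand. So $\kappa(\omega-\alpha)=\kappa(\omega)$, that is, $\kappa(\alpha)=z$.

On the weight space $2\omega-\alpha$, (3.2) reads
$$R(u\otimes u')=\sigma(\omega,\omega-\alpha)\,u'\otimes u,\qquad R(u'\otimes u)=\sigma(\omega-\alpha,\omega)\,u\otimes u'+a\,u'\otimes u$$
for some $a=a_i$. The determinant is $-\kappa(\omega)^2z^{-1}$, and the eigenvalue on the top summand is $\kappa(\omega)$. So the eigenvalue on $V_{2\omega-\alpha}$ is $-\kappa(\omega)z^{-1}$. Taking the trace gives
$$a_i=\kappa(\omega_i)\,(1-z_i^{-1}).\tag{3.5}$$
The square of the second eigenvalue is $\theta_{2\omega-\alpha}/\theta_\omega^2=\kappa(\omega)^2z^{-2}\theta_{-\alpha}$, so $\theta_{-\alpha_i}=1$.

We have shown that $b(\alpha_i,\lambda)=z_i^{\lambda_i}$. Comparing $b(\alpha_i,\alpha_j)$ with $b(\alpha_j,\alpha_i)$ along each edge of the Dynkin diagram gives $z_i=\xi^{m_i}$ for some $\xi$. This proves (3.4).

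By (3.4), $\kappa(\lambda+\alpha_i)=\kappa(\lambda)z_i^{\lambda_i+1}$. The function $q^{(\lambda|\lambda)}$ obeys the same rule, so $\tau$ is a quadratic form on $P/Q$. Replace $\mathcal C$ by $\mathcal C^{1/\tau}$, which has the same $\xi$, and construct $\mathcal F$ using $\sigma(\lambda,\mu)=q^{(\lambda|\mu)}$.

*Step 2: the case $\xi=1$.* Here $\sigma=1$, and $\theta$ is a character of $P$ trivial on $Q$. So all double braidings are trivial, and $R_{X,Y}=R_{Y,X}^{-1}$. By (3.2), the correction terms on the left lower the weight in $Y$, while those on the right raise it. Hence $R_{X,Y}$ is the flip.

By Tannaka duality [4], $\mathcal C$ is the representation category of a reductive group. This group is connected, because no nontrivial simple object generates a finite subcategory. An isomorphism between the Grothendieck semirings of connected reductive groups comes from an isomorphism of the groups [17]. Thus $\mathcal C$ is equivalent to $\mathcal U_1$.

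*Step 3: Chevalley generators.* Assume from now on that $\xi\ne1$. Let $K_\lambda$ act on weight $\beta$ by $q^{(\lambda|\beta)}$. By (3.2) there are natural operators $e_i,f_i$ on $\mathcal F(X)$, of weights $\alpha_i,-\alpha_i$, such that
$$R_{X,\omega_i}(x\otimes u_i)=u_i\otimes K_{\omega_i}x+u_i'\otimes e_ix+\cdots,$$
$$R_{X,\omega_i}(x\otimes u_i')=u_i'\otimes K_{\omega_i-\alpha_i}x+\cdots,$$
$$R_{\omega_i,X}(u_i\otimes x)=K_{\omega_i}x\otimes u_i,$$
$$R_{\omega_i,X}(u_i'\otimes x)=K_{\omega_i-\alpha_i}x\otimes u_i'+f_ix\otimes u_i.$$
The omitted terms have first factor of weight below $\omega_i-\alpha_i$. Taking $X=V_{\omega_i}$ gives $e_iu_i'=a_iu_i$ and $f_iu_i=a_iu_i'$.

By the hexagon axioms, $e_i$ acts on $\mathcal F(X)\otimes\mathcal F(Y)$ as $e_i\otimes K_{\omega_i}+K_{\omega_i-\alpha_i}\otimes e_i$, and the same formula holds for $f_i$. So $E_i=e_iK_{\alpha_i-\omega_i}$ and $F_i=f_iK_{-\omega_i}$ have the usual coproducts
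$$\Delta E_i=E_i\otimes K_{\alpha_i}+1\otimes E_i,\qquad\Delta F_i=F_i\otimes1+K_{-\alpha_i}\otimes F_i.\tag{3.6a}$$

We have $E_iu_j'=\delta_{ij}a_i'u_j$, where $a_i'$ is $a_i$ times a power of $q$. Since $E_i$ is natural, it commutes with $R_{\omega_j,X}$. Apply both composites to $u_j'\otimes x$ and compare the components along $u_j$:
$$\delta_{ij}a_i'K_{\omega_j+\alpha_i}+f_jE_i=\delta_{ij}a_i'K_{\omega_j-\alpha_j}+q^{(\alpha_i|\omega_j)}E_if_j.$$
Equivalently,
$$E_iF_j-F_jE_i=\delta_{ij}\,a_i'\,q^{-(\alpha_i|\omega_i)}\,(K_{\alpha_i}-K_{-\alpha_i}).\tag{3.6b}$$

*Step 4: $\xi$ is not a root of unity.* Let $\alpha_i$ be short, so that $z_i=\xi$ and $a_i\ne0$ by (3.5). For $n\ge1$ put $v=u_i^{\otimes n}$. By (3.6a), $F_iv\ne0$, so this vector spans the weight space $n\omega_i-\alpha_i$ of the top summand of $\mathcal F(V_{\omega_i}^{\otimes n})$.

Also by (3.6a), $E_i$ is nonzero on the weight space $n\omega_i-\alpha_i$ of the whole tensor power. It vanishes on the part of that space lying in the other summands, since these do not have the weight $n\omega_i$. Hence $E_iF_iv\ne0$. By (3.6b) this means $\xi^n\ne1$.

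*Step 5: the equivalence.* All $a_i$ are now nonzero. After rescaling the $E_i$, (3.6b) is the commutation relation of $U_q(\bar g)$. The submodule of $\mathcal F(V_\lambda)$ generated by $v_\lambda$ has as a quotient the simple $U_q(\bar g)$-module of highest weight $\lambda$. By Lemma 4 that quotient has the same dimension as $\mathcal F(V_\lambda)$. So $\mathcal F(V_\lambda)$ is this simple module, and $\mathcal F$ is a monoidal equivalence $\mathcal C\to\mathcal U_q$.

Both $R_{\lambda,Y}$ and the braiding of $\mathcal U_q$ are module maps sending $v_\lambda\otimes y$ to $K_\lambda y\otimes v_\lambda$. These vectors generate the tensor product, so the two maps agree. Part (3) is contained in Lemma 5. ∎

## 4. From small weights to all weights

Now let $k<\infty$, and put
$$s_1=3s_0h^\vee,\qquad s=2s_1+2s_0,\qquad M=6sh^\vee.$$

Let $\mathcal C$ have type $(\bar g,k)$, where $k\ge M$, and the same leading form as $\mathcal D_k$. Fix Cartan maps in $\mathcal C$ for $\sigma(\lambda,\mu)=q^{(\lambda|\mu)}$. Say that $\mathcal C$ *agrees with $\mathcal D_k$ up to size $M$* if there are linear isomorphisms
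$$\Phi:{\rm Hom}(W_\nu,W_\lambda\otimes W_\mu)\to{\rm Hom}(V_\nu,V_\lambda\otimes V_\mu),\qquad|\lambda|+|\mu|\le M,$$
which preserve the Cartan maps and the braidings, and which are compatible with associativity for triples of total size at most $M$.

Such a $\Phi$ is a braided monoidal equivalence defined on tensor products of total size at most $M$. In this range $\mathcal T_k$ and $\mathcal D_k$ coincide, and we use $\Phi$ to identify their objects and morphisms with those of $\mathcal C$. In this section the size of an object of $\mathcal T_k$ is used only for direct sums of modules $W_\lambda$.

We need two lemmas. The first says that in $\mathcal T_k$ every morphism with a small outgoing leg is a translate of a small morphism.

**Lemma 6** (stability): *Let $Z\in\mathcal T_k$ have size at most $n\le k$, let $\lambda,\lambda+\beta\in P_+^k$, and suppose $H_\lambda(Z)_\beta\ne0$. Then $\beta$ is a weight of $Z$. Suppose also that $\mu$ and $\lambda-\mu$ are dominant, with $\lambda_i-\mu_i\ge3n$ whenever $\mu_i>0$. Then $T_\mu:H_{\lambda-\mu}(Z)_\beta\to H_\lambda(Z)_\beta$ is a bijection.*

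*Proof.* For $\phi\in H_\lambda(Z)_\beta$, write $\phi(v_{\lambda+\beta})=v_\lambda\otimes z+\cdots$, where the omitted terms have first factor of lower weight. Because $W_\lambda$ is simple, $z\in Z_\beta$ determines $\phi$. So $\beta$ is a weight of $Z$.

The Dynkin labels of the weights of $Z$ have absolute value at most $3n$, so $\lambda-\mu+\beta$ is dominant. Translation does not change $z$, and hence is injective.

By Lemma 1, $\dim H_\lambda(Z)_\beta$ is a tensor product multiplicity for $\bar g$. By [26] it is the dimension of the space of vectors in $\bar Z_\beta$ killed by $e_i^{\lambda_i+1}$ for every $i$, where the $e_i$ are now the Chevalley generators of $\bar g$. Since $e_i^{3n+1}\bar Z=0$, this number is the same for $\lambda$ and $\lambda-\mu$. ∎

The second lemma holds in both $\mathcal T_k$ and $\mathcal C$. For $\phi\in H_\lambda(X\otimes Y)_\beta$ and a fundamental weight $\omega$, define
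$$L\phi=c_{X,\lambda}\,c_{\lambda,X}\,\phi,\qquad\Lambda_\omega\phi=p_{\omega,\lambda}\,\ell\,(1_\omega\otimes\phi)\,\iota_{\omega,\lambda+\beta}.$$
Here $\ell=c_{X,\lambda}\,c_{X,\omega}\,c_{\omega,X}\,c_{X,\lambda}^{-1}$ is an endomorphism of $V_\omega\otimes V_\lambda\otimes X$. Thus $L$ takes $X$ once around $V_\lambda$, while $\Lambda_\omega$ adds a strand $\omega$ and takes $X$ around that strand alone.

**Lemma 7** (loops): *Whenever the translations involved are defined,*
$$L\,T_\omega=\Lambda_\omega\,L,\qquad\Lambda_\omega\,T_\mu=T_\mu\,\Lambda_\omega.$$

*Proof.* The double braiding of $V_\omega\otimes V_\lambda$ with $X$ is $\ell\,c_{X,\lambda}c_{\lambda,X}$. This gives the first equation.

By naturality, $\Lambda_\omega T_\mu\phi$ is obtained from $1_\omega\otimes1_\mu\otimes\phi$ by applying a braid to $V_\omega\otimes V_\mu\otimes V_\lambda\otimes X$ and composing with Cartan maps on both sides. In terms of the elementary braids $B_1,B_2,B_3$, that braid is
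$$B_3B_2B_1^2B_2^{-1}B_3^{-1}=B_1^{-1}\,(B_3B_2^2B_3^{-1})\,B_1.$$
By (2.1), the Cartan maps absorb $B_1$ and $B_1^{-1}$, with mutually inverse scalars. What remains is $T_\mu\Lambda_\omega\phi$. ∎

Call a morphism between two words *local* if both words have size at most $s_1$.

**Theorem 2** (small weights suffice): *Let $k\ge M$.*

**(1)** *Every morphism between words in $\mathcal D_k$ is a linear combination of composites of morphisms $1\otimes f\otimes1$ with $f$ local.*

**(2)** *If $\mathcal C$ agrees with $\mathcal D_k$ up to size $M$, then $\mathcal C$ is equivalent to $\mathcal D_k$.*

*Proof.* For each $j$, let $\Omega_j$ be the natural endomorphism of the identity functor which encircles an object $U$ by a loop labelled $\omega=\omega_j$:
$$\Omega_j=(1_U\otimes{\rm ev})\,(c_{\omega,U}\,c_{U,\omega}\otimes1)\,(1_U\otimes{\rm coev}).$$
Here ${\rm coev}:\mathbf1\to W_\omega\otimes W_\omega^*$ and ${\rm ev}:W_\omega\otimes W_\omega^*\to\mathbf1$ are the duality maps of $\mathcal T_k$.

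On $W_\nu$, $\Omega_j$ acts by $\chi_{\omega_j}(\nu)$, or by its complex conjugate, according to convention. Since the fundamental weights form a fusion-generator, there are polynomials $\Pi_\nu$ in $\Omega_1,\dots,\Omega_r$ which act on $W_{\nu'}$ by $\delta_{\nu,\nu'}$, for all $\nu,\nu'\in P_+^k$.

(1) Let $\mathcal G$ be the span of the composites in question. The dual of a letter is a letter, so $\mathcal G$ contains the braidings and duality maps of all words. It therefore contains each $\Pi_\nu$.

Realise $W_\lambda$ as the top summand of a word, as in Lemma 2. The projections onto these summands and the Cartan maps then lie in $\mathcal G$. By Lemma 6 with $n=s_0$, each element of $H_\lambda(W_{\omega_j})_\beta$ is a translate of an element whose base weight has all labels at most $3s_0$. That element is local, so the translate lies in $\mathcal G$.

By (2.3), the morphisms from $\mathbf1$ to a word are spanned by products $\phi_1\triangleleft\cdots\triangleleft\phi_n$ of such elements, so they lie in $\mathcal G$. Duality gives all other morphisms.

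(2) We first construct maps $t$ from the spaces $H_\lambda(Z)_\beta$ of $\mathcal T_k$ to those of $\mathcal C$, for all $|Z|\le s$ and $\lambda,\lambda+\beta\in P_+^k$. Let $\lambda^\flat$ have the labels $\min\{\lambda_i,6s\}$, and put $\mu=\lambda-\lambda^\flat$. Using Lemma 6, set
$$t=T_\mu\,\Phi\,T_\mu^{-1},$$
and set $t=0$ on zero spaces. As $|\lambda^\flat|\le M-6s$, every use of $\Phi$ below is within its range.

*(a) The map $t$ is natural in $Z$, commutes with all translations, and equals $\Phi$ when $|\lambda|+|Z|\le M$. Also $t(1_\lambda)=1_\lambda$.*

This holds because $\Phi$ commutes with the translations in its range, and $(\lambda+\mu')^\flat-\lambda^\flat$ is dominant for every dominant $\mu'$.

*(b) If $|X|+|Y|\le s$, then $t$ commutes with $L$ on $H_\lambda(X\otimes Y)_\beta$.*

First, $t$ commutes with $\Lambda_\omega$. Indeed, write $\phi=T_\mu\phi_0$ with $\phi_0\in H_{\lambda^\flat}(X\otimes Y)_\beta$. By Lemma 7 and (a),
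$$t\Lambda_\omega\phi=T_\mu\Phi\Lambda_\omega\phi_0=T_\mu\Lambda_\omega\Phi\phi_0=\Lambda_\omega t\phi.$$

Now use induction on $|\lambda|$. If $\lambda=\lambda^\flat$, then $t=\Phi$ and the claim is clear. Otherwise Lemma 6 gives $\phi=T_\omega\phi'$ for some fundamental $\omega$, and
$$tL\phi=t\Lambda_\omega L\phi'=\Lambda_\omega L\,t\phi'=LT_\omega t\phi'=Lt\phi.$$

*(c) Define $\Omega_j$ in $\mathcal C$ using the images of ${\rm ev}$ and ${\rm coev}$ under $\Phi$. If $|X|+|Y|\le2s_1$, then $t$ commutes with $\Omega_j$, acting on $H_\lambda(X\otimes Y)_\beta$ through the object $V_\lambda\otimes X$.*

The double braiding of $V_\lambda\otimes X$ with $V_\omega$ is $c_{\omega,X}\,(c_{\omega,\lambda}c_{\lambda,\omega})\,c_{X,\omega}$. So $\Omega_j$ is a composite of one operator $L$ and of morphisms between objects of size at most $s$ which do not involve $V_\lambda$. Now apply (a) and (b).

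Taking $X=Y=\mathbf1$ shows that $\Omega_j$ has the same eigenvalue on $V_\nu$ as on $W_\nu$. So $\Pi_\nu$ acts on $V_{\nu'}$ by $\delta_{\nu,\nu'}$.

*(d) If $|X|+|Y|\le2s_1$, then $t(\phi\triangleleft\psi)=t\phi\triangleleft t\psi$ for all $\phi\in H_\lambda(X)_\beta$ and $\psi\in H_{\lambda+\beta}(Y)_\gamma$.*

We may assume that $\phi$ and $\psi$ are nonzero. Put $\mu=\lambda-\lambda^\flat$. When $\mu_i>0$, the $i$th labels of $\lambda^\flat$ and $\lambda^\flat+\beta$ are at least $3s$. So Lemma 6 gives $\phi=T_\mu\phi_0$ and $\psi=T_\mu\psi_0$.

On an element passing through $\nu'\in P_+^k$, the operator $\Pi_\nu$ of (c) acts by $\delta_{\nu,\nu'}$, by naturality. Lemma 3 therefore gives
$$T_\mu\phi_0\triangleleft T_\mu\psi_0=\Pi_{\lambda+\beta}\,T_\mu(\phi_0\triangleleft\psi_0)\tag{4.1}$$in $\mathcal T_k$. The same equation holds in $\mathcal C$ for $\Phi\phi_0$ and $\Phi\psi_0$. Apply $t$ to (4.1), and use (a) and (c).

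*(e) If $|Z|\le s_1$, then $t$ induces an isomorphism from the space $H_\lambda(Z)_\beta$ of $\mathcal D_k$ to that of $\mathcal C$.*

Consider the pairing
$$H_\lambda(Z)_\beta\times H_{\lambda+\beta}(Z^*)_{-\beta}\to H_\lambda(\mathbf1)_0=\mathbb C,\qquad(\phi,\psi)\mapsto{\rm ev}\,(\phi\triangleleft\psi).$$
It is preserved by $t$, by (a) and (d). In $\mathcal T_k$ it is a nonzero multiple of the trace pairing. Its radical therefore consists of the negligible morphisms, and its rank is the fusion multiplicity $N$ of $\lambda+\beta$ in the product of $\lambda$ with $Z$.

In $\mathcal C$ both spaces have dimension $N$. Hence $t$ is onto both of them, the pairing in $\mathcal C$ is nondegenerate, and the kernel of $t$ is the radical.

*(f) The equivalence.* Let $w$ be a word, with corresponding objects $W_w$ of $\mathcal D_k$ and $V_w$ of $\mathcal C$. By (2.3) and (e), the rule
$$\phi_1\triangleleft\cdots\triangleleft\phi_n\ \mapsto\ t\phi_1\triangleleft\cdots\triangleleft t\phi_n,$$
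with one factor for each letter, defines isomorphisms ${\rm Hom}(W_\nu,W_w)\to{\rm Hom}(V_\nu,V_w)$ for all $\nu\in P_+^k$. By semisimplicity these determine a fully faithful linear functor $\Psi$ from the words of $\mathcal D_k$ to the words of $\mathcal C$.

If $f$ is local, then $1\otimes f\otimes1$ changes only a segment $\phi_i\triangleleft\cdots\triangleleft\phi_j$ of total size at most $s_1$. By (d) and the naturality of $t$,
$$\Psi(1\otimes f\otimes1)=1\otimes\Phi(f)\otimes1.$$
By part (1), $\Psi$ is therefore a strict monoidal functor. It preserves the braidings of letters, so it is braided. Passing to direct sums and direct summands gives an equivalence $\mathcal D_k\to\mathcal C$ taking $W_\lambda$ to $V_\lambda$. ∎

## 5. Large level

Write $d_\lambda$ for the categorical dimension of $V_\lambda$, and $\varphi$ for Euler's function.

**Theorem 3** (large level): *For each simple Lie algebra $\bar g$ there is a $k_0$ such that the following hold for all finite $k\ge k_0$.*

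**(1)** *The leading form of any category of type $(\bar g,k)$ obeys (3.4), with $\xi$ a primitive $m\bar k$-th root of unity.*

**(2)** *Two categories of type $(\bar g,k)$ are equivalent iff they have the same leading form.*

**(3)** *Every category of type $(\bar g,k)$ is equivalent to a twist of a Galois conjugate of $\mathcal D_k$. The number of equivalence classes is $\varphi(m\bar k)$ times the number of quadratic forms on $P/Q$.*

*Proof.* Take any sequence $\mathcal C_j$ of categories of type $(\bar g,k_j)$ with $k_j\to\infty$, and fix a nonprincipal ultrafilter on the indices. Let $\mathbb K$ be the corresponding ultrapower of $\mathbb C$. It is algebraically closed of characteristic 0.

Let $\mathcal C_\infty$ have as objects the sequences $(X_j)$ of bounded size and bounded length, and as morphism spaces the ultraproducts of those of the $\mathcal C_j$. A fusion product of fixed weights is the ordinary tensor product at all large levels. So $\mathcal C_\infty$ has type $(\bar g,\infty)$ over $\mathbb K$, and Thm. 1 applies to it.

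By Łoś's theorem, a finite system of polynomial equations and inequations that holds for $\mathcal C_\infty$ holds for almost all $\mathcal C_j$. To prove a statement for all large $k$, it is enough to prove it for almost all terms of every such sequence.

(1) Two ribbon structures on a braided category differ by a monoidal automorphism of the identity functor. In type $(\bar g,\infty)$ such an automorphism is a character of $P/Q$. By Thm. 1, the dimensions in $\mathcal C_\infty$ are thus the usual quantum dimensions times such a character. In other words $d_\lambda={\rm ch}_\lambda(x)$, for a point $x\in{\rm Hom}(P,\mathbb K^\times)$ of the maximal torus with
$$x(\beta)=\xi^{m(\beta|\rho)}\qquad\text{for all }\beta\in Q.\tag{5.1}$$

Hence for almost all $j$ there are $\xi\in\mathbb C^\times$ and $x\in{\rm Hom}(P,\mathbb C^\times)$ such that (3.4) and (5.1) hold in $\mathcal C_j$, and $d_{\omega_i}={\rm ch}_{\omega_i}(x)$ for all $i$. Fix such a $j$, with $k=k_j$ large.

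The dimension is a one-dimensional representation of the fusion algebra, so it has the form (1.1) for some $\mu$. The fundamental characters separate the Weyl orbits in the torus. Therefore
$$x\ \text{ is Weyl-conjugate to }\ \exp[-2\pi{\rm i}\,(\mu+\rho)/\bar k].\tag{5.2}$$
In particular $x$ is regular, and $d_\lambda={\rm ch}_\lambda(x)$ for all $\lambda\in P_+^k$. Evaluating (5.2) on a long simple root gives $\xi^{m\bar k}=1$.

Simple objects of a semisimple ribbon category have nonzero dimension. By Weyl's character and denominator formulas, this says
$$\xi^{m(\lambda+\rho|\alpha)}\ne1\qquad\text{for all }\lambda\in P_+^k\text{ and all roots }\alpha>0.\tag{5.3}$$
The numbers $|\omega_i|$ have greatest common divisor 1. So for large $k$, $(\lambda+\rho|\tilde\alpha)$ takes every integer value from $\bar k/2$ to $\bar k-1$. Each proper divisor of $\bar k$ has a multiple in that range. By (5.3), $\xi^m$ has order exactly $\bar k$.

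If $m>1$ we must still exclude that $\xi$ has order $\bar k$. Let $\alpha$ be the highest short root, so that $m\alpha$ is the highest coroot. Its coefficients have greatest common divisor 1, so for large $k$ there is a dominant $\lambda$ with $m(\lambda+\rho|\alpha)=\bar k$. If $h$ is the Coxeter number, then $h>h^\vee$ and
$$|\lambda|\le m(\lambda|\alpha)=\bar k-h+1\le k.$$
So (5.3) gives $\xi^{\bar k}\ne1$.

(2) and (3). We first show that, for large $k$, a category with the same leading form as $\mathcal D_k$ is equivalent to $\mathcal D_k$. Let $\mathcal C_j$ be a sequence of such categories, with Cartan maps chosen as in Section 4. Form $\mathcal C_\infty$, and form $\mathcal D_\infty$ from the $\mathcal D_{k_j}$ in the same way.

These two categories have the same leading form $q^{(\lambda|\lambda)}$, and $\xi\ne1$. By Thm. 1(3), each is equivalent to $\mathcal U_q$, with its Cartan maps going to the standard ones. So there is an equivalence $\mathcal D_\infty\to\mathcal C_\infty$ preserving the Cartan maps.

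Its restriction to size at most $M$ is a finite family of invertible matrices obeying finitely many equations. Hence almost every $\mathcal C_j$ agrees with $\mathcal D_{k_j}$ up to size $M$. By Thm. 2, almost every $\mathcal C_j$ is equivalent to $\mathcal D_{k_j}$.

Now let $\mathcal C$ be any category of type $(\bar g,k)$, with $k$ large. By (1), some Galois conjugate of it has $\xi=\exp[2\pi{\rm i}/m\bar k]$. By (3.4), a twist of that conjugate has the leading form of $\mathcal D_k$, and so is equivalent to $\mathcal D_k$. The automorphism and the twist can be chosen to depend only on $\kappa$. This proves (2), and the first part of (3).

Every primitive $\xi$ occurs, by Galois conjugation. For fixed $\xi$, the solutions $\kappa$ of (3.4) are permuted simply transitively by twisting. This gives the count. ∎

For example, at large level there are exactly $\varphi(k+30)$ categories for $E_8$, $\varphi(2k+18)$ for $F_4$, and $4\varphi(k+18)$ for $E_7$. For $A_1$ the count is $4\varphi(k+2)$, which is the familiar number of choices for the Kauffman bracket variable.

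**Corollary 1** (positive dimensions): *For large $k$, a category of type $(\bar g,k)$ with all $d_\lambda>0$ is equivalent to a twist of $\mathcal D_k$ or of its complex conjugate. This applies in particular to unitary categories.*

*Proof.* By Perron-Frobenius, $\mu=0$ in (5.2). So as $\alpha$ runs over all roots, the numbers $\xi^{m(\rho|\alpha)}$ are a rearrangement of the numbers $\exp[2\pi{\rm i}\,(\rho|\alpha)/\bar k]$.

One of them is $\xi$ itself, so $\xi=\exp[2\pi{\rm i}\,n/m\bar k]$ with $|n|\le m(h^\vee-1)$. For large $k$ all the arguments involved are small, and comparing the largest ones gives $n=\pm1$. Now apply (3.4) and Thm. 3(2). ∎

**Corollary 2** ($S$ and $T$ determine the category): *For large $k$, any modular category whose modular data are the level $k$ Kac-Peterson matrices of $g$ is equivalent to $\mathcal D_k$ as a ribbon category.*

*Proof.* By Verlinde's formula the category has type $(\bar g,k)$. It has positive dimensions and the same $\theta$ as $\mathcal D_k$, hence the same $b$ and the same $\xi$. By Thm. 3 it is equivalent to $\mathcal D_k^\tau$ for some $\tau$.

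A braided fusion category has at most one ribbon structure with positive dimensions. For $\mathcal D_k^\tau$ that structure has balancing $\tau\theta$. So $\tau=1$, and the equivalence preserves the balancing. ∎

## 6. Extensions

Huang [13] proved that the modules of the level $k$ affine vertex operator algebra form a modular category, and its modular data are the Kac-Peterson matrices. At large level, Cor. 2 therefore recovers the equivalence of that category with $\mathcal D_k$, which is due to Kazhdan-Lusztig and Finkelberg [18,9] (see [27] for a recent account).

Cor. 2 applies equally to any other rational conformal field theory with these modular data, whatever its chiral algebra. The classifications of extensions and module categories of $\mathcal D_k$ in [11,5] then hold for that theory as well.

Three things are left open.

First, the ultraproduct in Section 5 is the only ineffective step. A quantitative form of Lemma 4 should give an explicit $k_0$, but we have not worked one out.

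Second, we prove nothing about the finitely many levels below $k_0$. For $F_4,E_6,E_7$ and $E_8$ these now appear to be the main remaining cases of Question 1.

Third, we have assumed a braiding. The dimension count of Lemma 4 makes little use of it, but the tensor structure (3.3a) and the loops of Lemma 7 depend on it. For $A_r$ no braiding is needed [19], and one obtains twists by 3-cocycles on $P/Q$. It is natural to expect the same for every $\bar g$.
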